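\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\den}{\operatorname{den}}
\newcommand{\gs}{\mathfrak{g}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{An inverse Furstenberg--S\'ark\"ozy theorem with exponent $6/7$}
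\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a square-difference-free subset of $\{1,\dots,N\}$ of size at least $N^{6/7+\eps}$ has its density increased by a power of $N$ on a long arithmetic progression. A set of that size with no such increment has at least the expected number of square differences, up to a small power of $N$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $A\subseteq[N]:=\{1,\dots,N\}$, let $r(A)$ be the number of pairs $(a,n)$ with $n\ge1$ and $a,a+n^2\in A$. We call $A$ \emph{square-difference-free} if $r(A)=0$. We prove the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $C=C(\eps)$ with the following property. Let $0<\delta\le 1/C$, let $N$ be large in terms of $\eps$ and $\delta$, and let $A\subseteq[N]$ have density $\alpha\ge N^{-1/7+\eps}$. Then either
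\[ r(A)\ge \alpha^2N^{3/2-C\delta},\]
or $A$ has density greater than $N^{\delta}\alpha$ on an arithmetic progression of length at least $\alpha^2N^{1-\eps}$.
\end{theorem}

A random set has $r(A)\asymp\alpha^2N^{3/2}$, and Section~\ref{sec:limits} shows that a loss linear in $\delta$ is unavoidable in the exponent. For square-difference-free sets we obtain the next statement.

\begin{corollary}\label{cor:relative}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large $N$. Let $B\subseteq[N]$ satisfy $|B|\ge N^{6/7+\eps}$, and let its density be at most $N^{\delta}|B|/N$ on every progression of length at least $N^{5/7}$. Then every square-difference-free $A\subseteq B$ has $|A|<N^{-\delta}|B|$.
\end{corollary}

To see this, take $\delta\le\eps/2$ small and suppose that $|A|\ge N^{-\delta}|B|$. Theorem~\ref{thm:main}, with parameters $\eps/2$ and $2\delta$, then gives $r(A)>0$.

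The case $B=[N]$ is a power saving for all square-difference-free sets. The case $B=A$ gives the bound
\[ |A|\le N^{6/7+o(1)}\]
for every square-difference-free set whose density increases by no more than a factor $N^{o(1)}$ on long progressions. No Fourier uniformity is assumed. The set may, for instance, lie in a single residue class to a modulus of size $N^{o(1)}$.

\subsection{History}
Write $s(N)$ for the largest size of a square-difference-free subset of $[N]$. Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} proved that $s(N)=o(N)$. S\'ark\"ozy's bound was strengthened by Pintz, Steiger and Szemer\'edi \cite{PSS} and by Bloom and Maynard \cite{BM}. Green and Sawhney \cite{GS} then obtained
\[ s(N)\ll N\exp(-c\sqrt{\log N}).\]
Fan and Lott \cite{FL} replaced $\sqrt{\log N}$ by $\sqrt{\log N\log\log N}$, and showed that the van der Corput method can go no further. A recent preprint of OpenAI \cite{OAI} proves that
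\[ s(N)\ll N^{1-c}\]
for an extremely small $c>0$. In the other direction, Ruzsa \cite{Ruz} showed that $s(N)\gg N^{0.733}$, and Krachun \cite{Kra} that $s(N)\gg N^{0.7527}$.

The theorem of \cite{OAI} gives no information about sets of density below $N^{-c}$. Theorem~\ref{thm:main} implies that theorem and applies down to density $N^{-1/7+\eps}$. We do not obtain a useful numerical value of $c$ for arbitrary sets: the exponent $6/7$ concerns sets without a polynomial density increment.

Our proof uses the central idea of \cite{OAI}, which is to measure a Fourier lift of $A$ in a seminorm built from reflection-positive measures over finite fields. The measures of Section~\ref{sec:rp} are those of \cite{OAI}, with smaller parameters and a sharper estimate. The expansion over exceptional primes in Section~\ref{sec:prog}, and the reduction to a single pair of vertices in Section~\ref{sec:exp}, also follow the outline of that paper.

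The difficulty is that the seminorm comes from a multilinear form of very high degree $L$, whose main term has size $\alpha^L$. To reach a reasonable density, every error has to be bounded relative to this main term, at a cost which does not grow with $L$. Theorem~\ref{thm:sieve} and Proposition~\ref{prop:tame} achieve this.

\subsection{A large sieve inequality for equidistributed functions}
For $\psi:[M]\to\C$ put $\wh\psi(\theta):=\E_{n\in[M]}\psi(n)e(-\theta n)$. Writing $\den\xi$ for the denominator of $\xi\in\Q/\Z$, set
\[ \En(\psi;Y):=\sum_{\den\xi\le Y}|\wh\psi(\xi)|^2.\]

\begin{theorem}\label{thm:sieve}
Let $m\ge1$ be an integer, let $\eta>0$, and let $1\le Y\le M$. Suppose that $|\psi|\le B$, and that the average of $|\psi|$ is at most $\Gamma$ on every residue class in $[M]$ of modulus at most $Y$. Then
\[ \En(\psi;Y)\ll_{m,\eta}Y^{\eta}\,\Gamma^2\Big(\frac B\Gamma\Big(1+\frac{Y^{2m}}M\Big)\Big)^{1/m}.\]
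\end{theorem}

This is a relative of the arithmetic level $d$ inequality \cite[Theorem~1.2]{GS}, and its proof uses the same duality step. It allows denominators as large as a fixed power of $M$. Other precedents are the energy estimate for rationals in \cite{BM}, global hypercontractivity \cite{KLLM,KLM}, and the moment bounds for lifts in \cite{OAI}.

\subsection{Structure of the paper}
Section~\ref{sec:lift} introduces lifts and bounds their moments. Section~\ref{sec:sieve} proves Theorem~\ref{thm:sieve} and applies it to $A$; the exponent $6/7$ arises there. In Section~\ref{sec:rp} we construct the seminorm, and in Section~\ref{sec:tame} we estimate it on lifts. In Section~\ref{sec:prog} we pass to a progression on which the seminorm is extremal, and show that the lift has many square differences modulo the large primes. Section~\ref{sec:exp} converts these into square differences in $A$. Section~\ref{sec:limits} discusses sharpness and what remains open.

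\subsection{Notation}
We write $e(\theta)=e^{2\pi i\theta}$, and $\E$ denotes an average. The symbols $\tau,\mu,\varphi$ denote the divisor, M\"obius and Euler functions, and $c_q(h)=\sum_{\den\xi=q}e(\xi h)$ is the Ramanujan sum. If $P=\{a+dy:y\in[M']\}$ lies in the domain of $\psi$, then $\psi^P:[M']\to\C$ is defined by $\psi^P(y):=\psi(a+dy)$. We give $\wh\Z=\prod_p\Z_p$ its Haar probability measure. All our functions on $\wh\Z$ factor through finite quotients.

\section{Liftings}\label{sec:lift}

If $F=\sum_\xi\wh F(\xi)e(\xi x)$ is a trigonometric polynomial on $\wh\Z$, let $F_q$ be the part with $\den\xi=q$. Likewise, for $\psi:[M]\to\C$ and $x\in\wh\Z$, put
\[ \psi_q(x):=\sum_{\den\xi=q}\wh\psi(\xi)e(\xi x)=\E_{n\in[M]}\psi(n)c_q(x-n).\]
Let $P(d,a):=\{n\in[M]:n\equiv a\ (\mathrm{mod}\ d)\}$.

\begin{lemma}\label{lem:restrict}
For $d\le M$ and any $a$ and $Y$,
\[ \sum_{q\le Y}\E_{x\equiv a\,(d)}|\psi_{dq}(x)|^2\le4\tau(d)^2\max_{d'\mid d}\En(\psi^{P(d',a)};Y).\]
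\end{lemma}
\begin{proof}
One checks on prime powers that
\[ c_{dq}(h)=\sum_{k\mid d,\ (k,q)=1}\mu(k)\,\frac dk\,\one_{(d/k)\mid h}\,c_q(hk/d).\]
Write $x=a+dz$, $d'=d/k$ and $P=P(d',a)$. The term $k$ contributes $\mu(k)(d'|P|/M)(\psi^P)_q(kz+z_0)$ to $\psi_{dq}(x)$, where $z_0$ is independent of $z$. We have $d'|P|/M\le2$, and $kz$ is uniform modulo $q$. Now apply the triangle inequality.
\end{proof}

The next lemma is a mixed-norm variant of Finner's inequality \cite{Fin}.

\begin{lemma}\label{lem:holder}
Let $V$ be a set of size $\ell\ge2$. For each $I\subseteq V$ with $|I|\ge2$, let $z_I$ range over a finite set equipped with a measure. For $v\in V$ let $G_v\ge0$ be a function of $(z_I)_{I\ni v}$. Define $S_{v,k}$ by taking the $L^2$ norm of $G_v$ in its variables with $|I|\le k$, and then the supremum over its other variables. Then
\[ \int\prod_{v}G_v\le\prod_v\prod_{k=2}^{\ell}S_{v,k}^{\vartheta_k},\]
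where the numbers $\vartheta_k>0$ are determined by $\sum_{k=j}^{\ell}\vartheta_k=2/j$ for $2\le j\le\ell$.
\end{lemma}
\begin{proof}
Integrate the variables in order of increasing $|I|$. At $z_I$, apply H\"older's inequality with exponent $|I|$ to the $|I|$ factors depending on it. This bounds the integral by the product of the iterated norms of the $G_v$ with exponents $|I|$. Now write $G_v=\prod_kG_v^{\vartheta_k}$. Since $1/|I|=\sum_k\vartheta_k\cdot\frac12\one_{|I|\le k}$, H\"older's inequality in each variable bounds the iterated norm of $G_v$ by $\prod_kS_{v,k}^{\vartheta_k}$.
\end{proof}

\begin{lemma}\label{lem:moment}
Let $F=\sum_{q\le Y}F_q$. For every integer $m\ge1$ and every $\eta>0$,
\[ \|F\|_{L^{2m}(\wh\Z)}^2\ll_{m,\eta}Y^\eta\max_{d,a}\sum_{q\le Y/d}\E_{x\equiv a\,(d)}|F_{dq}(x)|^2.\]
\end{lemma}
\begin{proof}
The $p$-adic digits $x_{p,i}$ of $x$ are independent and uniform. The function $F_q$ depends only on the digits in the positions $T(q):=\{(p,i):i\ge0,\ p^{i+1}\mid q\}$. For each $p\mid q$, it has mean zero in the last of these digits at $p$.

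Expand $\E|F|^{2m}$ as a sum over $(q_1,\dots,q_{2m})$. If some position lies in exactly one $T(q_j)$, then so does the last position of $T(q_j)$ at that prime, and the term vanishes. In any other term, let $T_I$ be the set of positions lying in $T(q_j)$ precisely for $j\in I$. Only sets with $|I|\ge2$ occur.

Let $z_I$ consist of a subset $T_I$ of $\bigcup_{q\le Y}T(q)$, with counting measure, together with values for its digits, with uniform probability measure. Call $(T_I)_{I\ni j}$ \emph{admissible} if it arises as above from some tuple. In that case put $G_j:=|F_{q_j}|$, evaluated at the given digits, and otherwise put $G_j:=0$. Then $\E|F|^{2m}\le\int\prod_jG_j$.

An admissible family is determined by $q_j$ and the numbers $(q_j,q_l)$, so at most $\tau(q_j)^{2m}$ families correspond to each $q_j$. Moreover, the union of its members with $|I|>k$ has the form $T(d)$ with $d\mid q_j$. Fixing those variables therefore fixes $d$ and the class of $x$ modulo $d$. By the divisor bound, $S_{j,k}^2$ is bounded by the right-hand side of the asserted inequality. Lemma~\ref{lem:holder} finishes the proof.
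\end{proof}

\section{Proof of the large sieve inequality}\label{sec:sieve}

We use the classical large sieve \cite{Mon} in the two equivalent forms
\begin{equation}\label{eq:ls}
\En(\psi;Y)\le\Big(1+\frac{Y^2}M\Big)\E_{[M]}|\psi|^2,\qquad \E_{[M]}|F|^2\le\Big(1+\frac{Y^2}M\Big)\E_{\wh\Z}|F|^2,
\end{equation}
the second being valid when $F=\sum_{q\le Y}F_q$.

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
Let $\En^*$ be the maximum of $\En(\psi^{P(d,a)};Y/d)$ over all $d\le Y$ and all $a$. Let it be attained at $P=P(d,a)$, and set $F:=\sum_{q\le Y/d}(\psi^P)_q$. Lemmas~\ref{lem:moment} and~\ref{lem:restrict} and maximality give $\|F\|_{L^{2m}}^2\ll Y^\eta\En^*$. The frequencies of $F^m$ have denominator at most $(Y/d)^m$, and $|P|\ge M/2d$. Hence \eqref{eq:ls} gives
\[ \E_{y\le|P|}|F(y)|^{2m}\ll(1+Y^{2m}/M)(Y^\eta\En^*)^m.\]
On the other hand, by H\"older's inequality,
\[ \En^*=\E_{y\le|P|}\psi^P(y)\overline{F(y)}\le\Gamma^{1-1/2m}\Big(B\,\E_{y\le|P|}|F(y)|^{2m}\Big)^{1/2m}.\]
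Rearranging gives the stated bound for $\En^*$, and $\En(\psi;Y)\le\En^*$.
\end{proof}

From now until the end of Section~\ref{sec:exp}, let $A$ be as in Theorem~\ref{thm:main}, and suppose that the second alternative fails. Necessarily $\eps\le1/7$. Put
\[ f:=\alpha^{-1}\one_A,\qquad\Delta:=N^\delta,\qquad\kappa:=\eps/2.\]
Thus $f$ has average at most $\Delta$ on every progression of length at least $\alpha^2N^{1-\eps}$. We write $X\lessapprox X'$ if $X\le\Delta^{O(1)}X'$ for all $N\ge N_0(\eps,\delta)$, where the exponent $O(1)$ is \emph{absolute}. This notation absorbs any factor $N^{o(1)}$.

\begin{lemma}\label{lem:energy}
Let $P\subseteq[N]$ be a progression of length $M\ge N^{1-\eps/3}$, and let $\psi:[M]\to\C$ satisfy $|\psi|\le f^P$. Then $\En(\psi;Y)\lessapprox Y^{1/2-\kappa}$ for $1\le Y\le M^{1/2}$.
\end{lemma}
\begin{proof}
If $Y\ge\alpha^{-2}N^{\eps/2}$, then \eqref{eq:ls} gives $\En(\psi;Y)\le2\Delta/\alpha\le2\Delta Y^{1/2}N^{-\eps/4}$, which suffices. Otherwise the classes of modulus at most $Y$ have length at least $M/2Y\ge\alpha^2N^{1-\eps}$. So Theorem~\ref{thm:sieve} applies with $B=1/\alpha$ and $\Gamma=\Delta$.

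If $Y\ge M^{1/4}$, take $m=2$. We get $\En(\psi;Y)\lessapprox Y^{1/2}(Y^3/\alpha M)^{1/2}$, and this suffices because
\begin{equation}\label{eq:seven}
Y^3/\alpha M\le\alpha^{-7}N^{3\eps/2}/M\le N^{-5\eps}.
\end{equation}
If $Y<M^{1/4}$, take the largest $m\le2+\lfloor1/\delta\rfloor$ with $Y^{2m}\le M$. Then $m\ge2$ and $\En(\psi;Y)\lessapprox\alpha^{-1/m}$. If $m=2+\lfloor1/\delta\rfloor$, then $\alpha^{-1/m}\le\Delta$. If not, then $Y^{3m}\ge Y^{2m+2}>M\ge\alpha^{-7}$, so $\alpha^{-1/m}\le Y^{3/7}\le Y^{1/2-\kappa}$.
\end{proof}

\section{Reflection-positive measures}\label{sec:rp}

This section adapts \cite[Section~3]{OAI}. We give full proofs, since we need a saving of $p^{-1/2}$ where that paper uses $p^{-1/8}$. Implied constants in this section are absolute.

Let $H:=\Z/6\Z$, $V:=H^5$ and $L:=|V|$. A \emph{cut} is specified by $b\in[5]$ and $k\in H$. It has the half $V_+:=\{v:v_b\in\{k,k+1,k+2\}\}$, and the reflection $\sigma$ which replaces $v_b$ by $2k-1-v_b$. This reflection exchanges $V_+$ with its complement. A measure $\nu$ on $\F_p^V$ is \emph{reflection positive} if, for every cut, it is $\sigma$-invariant and
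\[ \mathcal B_\nu(\Phi):=\int\Phi\big((x_v)_{v\in V_+}\big)\Phi\big((x_{\sigma v})_{v\in V_+}\big)\,d\nu(x)\ge0\quad\text{for all real }\Phi.\]

Define $\rho:H\to H$ by $\rho(i)=i+2$ for even $i$, and $\rho(i)=i-2$ for odd $i$. It commutes with the reflections, and neither $\rho$ nor $\rho^2$ has a fixed point. For tuples $u,u'$ of at most five elements of $H$, write $u\to u'$ if $u'_b=\rho(u_b)$ for at least three coordinates $b$. This directed graph has no loops and no opposite arcs. Let $\one_\Box$ be the indicator of the nonzero squares in $\F_p$, and put
\[ I_\emptyset(x):=\prod_{v\to w}\one_\Box(x_w-x_v),\qquad v_1:=(0,0,0,0,0),\qquad v_2:=(2,2,2,2,2).\]

We shall use the following observation twice. Consider a product of factors $\one_\Box(x_w-x_v)$ over $h$ arcs, with no loops and no two arcs joining the same pair of variables. Replacing the factors by $\frac12$ one at a time writes the product as
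\begin{equation}\label{eq:telescope}
2^{-h}+\sum_{v\to w}K_{vw}(x).
\end{equation}
Once all variables other than $x_v,x_w$ are fixed, $K_{vw}$ equals $\one_\Box(x_w-x_v)-\frac12$ times a $1$-bounded function of $x_v$ and a $1$-bounded function of $x_w$. By the evaluation of Gauss sums, it is then the kernel of an operator on $L^2(\F_p)$ of norm at most $p^{-1/2}$.

\begin{proposition}\label{prop:law}
For every large prime $p$ there is a reflection-positive probability measure $\lambda_p=\lambda_p^{\rm good}+\lambda_p^{\rm bad}$ on $\F_p^V$ with the following properties.
\begin{enumerate}
\item Both summands are nonnegative. Both are invariant under the maps $x\mapsto u^2x+a$, $u\ne0$, applied simultaneously at all vertices.
\item The mass of $\lambda_p^{\rm bad}$ is $O(p^{-3/2})$. On the support of $\lambda_p^{\rm good}$, the difference $x_{v_2}-x_{v_1}$ is a nonzero square.
\item Let $\lambda_p^\circ$ be $\lambda_p^{\rm good}$ normalised to mass one. Each of $\lambda_p,\lambda_p^\circ$ is the sum of an $O(1)$ multiple of $I_\emptyset(x)\,dx$, where $dx$ is uniform probability measure, and a nonnegative translation-invariant measure of mass $O(p^{-1/2})$.
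\end{enumerate}
\end{proposition}
\begin{proof}
Let $S\subseteq[5]$ with $|S|\le3$. For each $u\in H^{[5]\setminus S}$ take a list $y_{u,1},\dots,y_{u,3^{|S|}}$ of elements of $\F_p$. For each $v\in V$ take an index $j_v\in[3^{|S|}]$. All these choices are uniform and independent. Put
\[ I_S(y):=\prod_{u\to u'}\prod_{i,i'}\one_\Box(y_{u',i'}-y_{u,i}),\qquad W_S(j):=\prod_{\{v,w\}}2^{J_{vw}\one_{j_v=j_w}}.\]
Here $J_{vw}=0$ unless $v,w$ differ in exactly one coordinate, and that coordinate lies in $S$. In that case $J_{vw}$ is $2$, $0$ or $1$ according as the difference is $\pm1$, $\pm2$ or $3$. Weight the choices by $I_SW_S$. Let $\nu_S$ be the resulting measure of the tuple $x_v:=y_{u(v),j_v}$, where $u(v)$ is $v$ with the coordinates in $S$ deleted. It is invariant under all reflections and under the maps in (1).

Fix a cut $(b,k)$ and a real function $\Phi$. Write $N_S:=\E_{y,j}I_S(y)\Phi((x_v)_{v\in V_+})^2$.

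\emph{Case 1: $b\in S$.} The vertices $v$ and $\sigma v$ use the same list. Consider a line in direction $b$. Call its indices at $k,k+1,k+2$ respectively $j_0,j_1,j_2$, and call the indices at their reflections $j'_0,j'_1,j'_2$. The pairs on this line which cross the cut contribute to $W_S$ the factor
\[ \prod_{i=0}^2(1+\one_{j_i=j_i'})\cdot2^{\sum_{i,i'\in\{0,2\}}\one_{j_i=j'_{i'}}}.\]
As a matrix in $(j,j')$, the first product dominates the identity. The second factor is the exponential of a Gram matrix, so it is positive semidefinite with diagonal entries at least $1$. By Schur's product theorem, the displayed matrix dominates the identity. So does the tensor product over all lines. The pairs within the two halves conjugate this by a diagonal matrix with entries at least $1$. Averaging over $y$ gives $\mathcal B_{\nu_S}(\Phi)\gg N_S$.

\emph{Case 2: $b\notin S$.} The lists and indices now split into two independent halves. We have $W_S=W_+W_-$ and $I_S=I_+I_-K$, where $K$ collects the constraints crossing the cut. Thus $\mathcal B_{\nu_S}(\Phi)=\langle G,KG\rangle$, where $G:=I_+\E_jW_+\Phi$ is a function of the lists in one half. If $|S|=3$, there are no constraints and this is nonnegative.

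If $|S|\le2$, expand $K$ as in \eqref{eq:telescope}. The constant term contributes a nonnegative amount. By the operator bound and Cauchy--Schwarz, each other term contributes at most $p^{-1/2}\|G\|_2^2$ in modulus. Hence
\[ \mathcal B_{\nu_S}(\Phi)\ge-O(p^{-1/2})\,\E\, I_+\Phi^2.\]
In the half $V_+$, concatenate each three lists whose addresses $u$ differ only in coordinate $b$. This gives a system of lists for $S\cup\{b\}$, and $I_+\le I_{S\cup\{b\}}$. With probability $\gg1$, the longer index of every $v\in V_+$ falls in the part of the list which came from $u(v)$. Therefore $\E\,I_+\Phi^2\ll N_{S\cup\{b\}}$.

Pair each $S\not\ni b$ of size at most $2$ with $S\cup\{b\}$. The two cases show that $\sum_{|S|\le3}(C_0p^{-1/2})^{|S|}\nu_S$ is reflection positive if $C_0$ is a large constant. Each $\nu_S$ has mass $O(1)$. Also $\nu_\emptyset=I_\emptyset(x)\,dx$, which has mass $\gg1$ by \eqref{eq:telescope}. Normalise the sum to obtain $\lambda_p$, and let $\lambda_p^{\rm bad}$ consist of the terms with $|S|=3$. If $|S|\le2$ then $u(v_1)\to u(v_2)$. This gives (2), and (1) and (3) are clear.
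\end{proof}

Fix an absolute constant $p_0\ge2$ so large that the proposition holds for $p>p_0$, with $\lambda_p^{\rm bad}$ of mass at most $p^{-4/3}$, and so that
\begin{equation}\label{eq:p0}
3^L\sum_{t>p_0}t^{-7/6}\le\tfrac18.
\end{equation}
For a parameter $R$, let $\Omega:=\prod_{p_0<p\le R}\F_p$, a quotient of $\wh\Z$. For functions $F_v$ on $\Omega$ put
\[ \Lambda((F_v)_{v\in V}):=\int\prod_vF_v(x_v)\,d\Big(\bigotimes_p\lambda_p\Big)(x).\]
Define $\Lambda^\circ$ in the same way from the $\lambda_p^\circ$. Tensor products of positive semidefinite matrices are positive semidefinite, so $\bigotimes_p\lambda_p$ is reflection positive. For real $F$ we may therefore define $\|F\|:=\Lambda(F,\dots,F)^{1/L}$. The next lemma is the chessboard estimate \cite{FILS} and its standard consequences.

\begin{lemma}\label{lem:norm}
For real functions, $|\Lambda((F_v))|\le\prod_v\|F_v\|$. The function $\|\cdot\|$ is a seminorm, invariant under $x\mapsto u^2x+a$ for units $u\in\Omega$. It does not increase when some coordinates of $\Omega$ are averaged out; in particular $\|F\|\ge|\E F|$. Finally,
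\begin{equation}\label{eq:convex}
\|F+G\|^L+\|F-G\|^L\le\big(2\max(\|F\|,\|G\|)\big)^L.
\end{equation}
\end{lemma}
\begin{proof}
The \emph{fold} of a cut is the map $\pi:V\to V_+$ which is the identity on $V_+$ and equals $\sigma$ elsewhere. Among all assignments $\iota$ of the given functions to the vertices, with repetition allowed, choose one maximising $|\Lambda(\iota)|$. Cauchy--Schwarz gives $\Lambda(\iota)^2\le\Lambda(\iota\circ\pi)\Lambda(\iota\circ\pi')$, where $\pi'$ folds onto the opposite half. So $\iota\circ\pi$ is again a maximiser.

The folds with $k=0,5,4$, applied in turn, map $H$ onto $\{0,1,2\}$, $\{0,1\}$ and $\{0\}$. Doing this in each coordinate shows that some constant assignment is a maximiser. Thus $|\Lambda((F_v))|\le\max_v\|F_v\|^L$, and rescaling the $F_v$ gives the first claim.

The triangle inequality follows by expanding $\Lambda(F+G,\dots,F+G)$. So does \eqref{eq:convex}, since the terms with an odd number of copies of $G$ cancel. Invariance comes from Proposition~\ref{prop:law}(1). Averaging out coordinates is an average of translations.
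\end{proof}

\section{The seminorm of a lift}\label{sec:tame}

Let $C_1$ be an absolute constant, large in comparison with all the exponents implicit in $\lessapprox$ below. Set
\[ Q:=\Delta^{C_1/\kappa},\qquad R:=Q^{5L/\kappa},\qquad C:=1000LC_1\kappa^{-2}\eps^{-1}.\]
The condition $\delta\le1/C$ gives $R\le N^{\eps/200}$, and we also have $R^2\le N^{C\delta}$. Let $\mathcal D$ be the set of squarefree $q\le R$ with no prime factor up to $p_0$. The \emph{lift} of $f$ on a progression $P$ is the real function on $\Omega$ given by
\[ F^P:=\sum_{q\in\mathcal D}(f^P)_q.\]

\begin{definition}
A real function $F=\sum_{q\in\mathcal D}F_q$ is \emph{$K$-tame} if, for all $d$, $a$ and $Y\ge1$,
\[ \sum_{q\le Y}\E_{x\equiv a\,(d)}|F_{dq}(x)|^2\le K^2Y^{1/2-\kappa}.\]
\end{definition}

Only $d,Y\le R$ need to be checked. So Lemmas~\ref{lem:restrict} and~\ref{lem:energy} show that $F^P$ is $\Delta^{O(1)}$-tame whenever $|P|\ge N/R^2$. Tameness is preserved by deleting some of the $F_q$, and by invertible affine changes of variable.

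Let $t$ be a product of distinct primes in $(p_0,R]$. Let $F|_{t,b}$ be the function on $\Omega$ obtained from $F$ by setting the coordinates $p\mid t$ equal to $b$. For $(q,t)=1$, its component of denominator $q$ is $\sum_{t'\mid t}F_{t'q}|_{t,b}$, and its other components vanish. Hence $F|_{t,b}$ is $\tau(t)K$-tame when $F$ is $K$-tame.

\begin{proposition}\label{prop:tame}
Let $F_v$ be $K_v$-tame for each $v\in V$. Suppose that one of these functions has only frequencies of denominator at least $Y\ge1$. Then
\[ |\Lambda((F_v))|+|\Lambda^\circ((F_v))|\lessapprox Y^{-\kappa}\prod_vK_v.\]
\end{proposition}
\begin{proof}
The argument is the same for both forms. Expand each $F_v$ into its components $F_{v,q_v}$. Fix $(q_v)$, and let $r$ be the least common multiple of the $q_v$. We may assume $r\ge Y$. Primes not dividing $r$ integrate to $1$. By translation invariance the one-vertex marginals are uniform, so the term vanishes unless each $p\mid r$ divides at least two of the $q_v$.

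At each $p\mid r$, use Proposition~\ref{prop:law}(3) and \eqref{eq:telescope} to split the local measure into $O(1)$ pieces. The uniform piece contributes zero, since some $F_{v,q_v}$ has mean zero in the coordinate $p$. Every other piece is an $O(1)$ multiple either of some $K_{vw}(x)\,dx$, or of $p^{-1/2}\bar\nu_p$, where $\bar\nu_p$ is a fixed probability measure with uniform marginals. Choose one such piece for each $p\mid r$. Let $r'$ be the product of the primes at which $\bar\nu_p$ is chosen.

At each $p\mid r'$, condition on all the variables, and call their values $a_v$. At each $p\mid r/r'$, condition on all but the two variables of the chosen arc. Those two variables are joined by an operator of norm at most $p^{-1/2}$, which we apply to one of the two functions concerned. Each remaining variable then occurs in exactly two functions. So Lemma~\ref{lem:holder}, with only sets $I$ of size two carrying variables, bounds the integral by the product of the $L^2$ norms. The variables conditioned on at $p\mid r/r'$ are independent and uniform. Averaging over them and using Cauchy--Schwarz, we find that the term $(q_v)$ is
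\begin{equation}\label{eq:term}
\lessapprox r^{-1/2}\sum_{r'\mid r}\E_{a}\prod_vG_v,\qquad G_v:=\big(\E_{x\equiv a_v\,(r')}|F_{v,q_v}(x)|^2\big)^{1/2},
\end{equation}
where $a$ has law $\bigotimes_{p\mid r'}\bar\nu_p$.

It remains to sum over $(q_v)$. For $|I|\ge2$, let $r_I$ be the product of the primes dividing $q_v$ precisely for $v\in I$. At the cost of a power of $\log N$, restrict to dyadic ranges $R_I\le r_I<2R_I$, with $\prod_IR_I\gg Y$. Let $z_I$ consist of $r_I$ and its divisor $r_I':=(r_I,r')$, with counting measure, together with the coordinates of $a$ at the primes dividing $r'_I$. Then $G_v$ depends only on $(z_I)_{I\ni v}$. We set it to zero when the numbers $r_I$, $I\ni v$, are not pairwise coprime.

We estimate $S_{v,k}$. Fix the $z_I$ with $I\ni v$ and $|I|>k$, and let $d$ be the product of the corresponding $r_I$. Integrate $G_v^2$ over its other variables. Each value of $q=q_v/d$ occurs $N^{o(1)}$ times, and the unfixed coordinates of $a_v$ are uniform. The result is therefore at most $N^{o(1)}$ times an average, over some classes $a$ modulo $d$, of sums $\sum_q\E_{x\equiv a\,(d)}|F_{v,dq}(x)|^2$. Here $q\le\prod_{I\ni v,\,|I|\le k}2R_I$, so tameness gives
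\[ S_{v,k}\lessapprox K_v\prod_{I\ni v,\ |I|\le k}R_I^{1/4-\kappa/2}.\]
In Lemma~\ref{lem:holder}, the total exponent of $R_I$ is thus
\[ |I|\cdot\frac2{|I|}\cdot\Big(\frac14-\frac\kappa2\Big)=\frac12-\kappa,\]
however many vertices share $r_I$. Including the factor $r^{-1/2}$ in \eqref{eq:term}, the sum is $\lessapprox\prod_IR_I^{-\kappa}\prod_vK_v$, as required.
\end{proof}

In particular, if $F$ is $K$-tame and has only frequencies of denominator at least $Y\ge1$, then
\begin{equation}\label{eq:normtail}
\|F\|\lessapprox KY^{-\kappa/L}.
\end{equation}

\section{Choosing a progression}\label{sec:prog}

Put $D:=2\prod_{p\le p_0}p$, and let $c>0$ be sufficiently small in terms of the absolute constants $D$ and $L$. Among all progressions in $[N]$ with square common difference and length at least $N/R^2$, choose $P$ to maximise $\|F^P\|\,|P|^c$. Write $F:=F^P$ and $M:=|P|$. We have $\|F^{[N]}\|\ge1$, and \eqref{eq:normtail} gives $\|F\|\lessapprox1$. Hence
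\begin{equation}\label{eq:long}
\|F\|\ge1,\qquad M\ge N\Delta^{-O(1)}.
\end{equation}

Cut $[M]$ at $M/3$ and $2M/3$, and split each part into residue classes modulo $D^2$. Call the pieces $J_j$, and put $w_j:=|J_j|/M\ge1/4D^2$. Number them so that
\[ J_1=\{y\le M/3:y\equiv0\ (D^2)\},\qquad J_2=\{y>2M/3:y\equiv1\ (D^2)\}.\]
Define
\[ \psi_j:=w_j^{-1}f^P\one_{J_j},\qquad G_j:=\sum_{q\in\mathcal D}(\psi_j)_q,\]
so that $F=\sum_jw_jG_j$. The piece $J_j$ corresponds to a subprogression $P_j$ of $P$ with square difference, and $G_j(x)=F^{P_j}(D^{-2}(x-a_j))$ for some integer $a_j$. So $G_j$ is $\Delta^{O(1)}$-tame and $\|G_j\|=\|F^{P_j}\|$.

\begin{lemma}\label{lem:close}
We have $\|F-G_j\|\le\frac1{10}\|F\|$ for all $j$.
\end{lemma}
\begin{proof}
Let $1+\beta:=(4D^2)^c$. By maximality, $\|G_j\|\le(1+\beta)\|F\|$ for all $j$. Since $2F=\sum_jw_j(F+G_j)$, the triangle inequality forces $\|F+G_j\|\ge(2-4D^2\beta)\|F\|$. By \eqref{eq:convex},
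\[ \|F-G_j\|^L\le\big((2+2\beta)^L-(2-4D^2\beta)^L\big)\|F\|^L.\]
This suffices when $c$ is small.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $G$ be one of $F,G_1,G_2$, and let $t\le R^{1/2}$ lie in $\mathcal D$. Then $\|G|_{t,b}\|\le3t^{2c}\|F\|$ for every $b$.
\end{lemma}
\begin{proof}
By affine invariance we may take $G=F^{P'}$, where $P'$ is one of $P,P_1,P_2$. Let $\Pi$ be the projection onto the frequencies whose denominator lies in $\mathcal D$, is coprime to $t$, and is at most $R/t$. For such a frequency $\xi$, the Fourier coefficient of $G|_{t,b}$ is
\[ \sum_{i\bmod t}\wh{f^{P'}}(\xi+i/t)\,e(ib/t)=\frac t{|P'|}\sum_{y\equiv b\,(t)}f^{P'}(y)e(-\xi y).\]
Split the last sum into classes modulo $t^2$. These correspond to progressions $P''$ with square difference and length at least $M/(8D^2t^2)\ge N/R^2$. Thus $\Pi(G|_{t,b})$ is a nonnegative combination of the functions $\Pi F^{P''}$, with total weight $1+o(1)$. Each of them is composed with a map $x\mapsto t^{-2}(x-a)$ in the coordinates $p\nmid t$, which preserves the seminorm.

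By \eqref{eq:normtail}, $G|_{t,b}$ differs from $\Pi(G|_{t,b})$ in seminorm by $\lessapprox R^{-\kappa/2L}=Q^{-5/2}$. Likewise, $\Pi F^{P''}$ differs by this amount from the average of $F^{P''}$ over the coordinates $p\mid t$. Lemma~\ref{lem:norm} and maximality now give
\[ \|G|_{t,b}\|\le(1+o(1))(8D^2t^2)^c\|F\|+o(1).\]
Since $\|F\|\ge1$ and $(8D^2)^c\le2$, the result follows.
\end{proof}

Let $\mathbf G$ be the tuple with $G_1$ at $v_1$, with $G_2$ at $v_2$, and with $F$ at every other vertex.

\begin{proposition}\label{prop:local}
We have $\Lambda^\circ(\mathbf G)\ge\frac12$.
\end{proposition}
\begin{proof}
Integrate $\prod_v\mathbf G_v(x_v)$ against $\bigotimes_p(\lambda_p-\lambda_p^{\rm bad})$. Expand according to the product $t$ of the primes at which $\lambda_p^{\rm bad}$ is chosen. The term $t=1$ is $\Lambda(\mathbf G)$, which is at least $\frac34\|F\|^L$ by Lemmas~\ref{lem:norm} and~\ref{lem:close}.

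For $t>1$, condition on the coordinates $p\mid t$ and apply Lemma~\ref{lem:norm}. The term has modulus at most
\[ t^{-4/3}\prod_v\max_b\|\mathbf G_v|_{t,b}\|.\]
We may assume that $2cL\le1/6$. By Lemma~\ref{lem:fibre} and \eqref{eq:p0}, the terms with $1<t\le R^{1/2}$ total at most $\frac18\|F\|^L$. By \eqref{eq:normtail}, the others total $\lessapprox\sum_{t>R^{1/2}}\tau(t)^Lt^{-4/3}\ll R^{-1/8}$, and so are $o(1)$. The integral is therefore at least $\frac12$. Normalising the measure can only increase it.
\end{proof}

\section{Exponential sums and the end of the argument}\label{sec:exp}

\subsection{Reduction to two vertices}
At the vertices other than $v_1,v_2$, replace $F$ by $\sum_{q\le Q}F_q$. By Proposition~\ref{prop:tame}, this changes $\Lambda^\circ(\mathbf G)$ by $\lessapprox Q^{-\kappa}$, and hence by $o(1)$. Expand the truncated functions into characters. There are at most $Q^{2L}$ terms, each with coefficient $\lessapprox1$. So there are frequencies $\xi_v$, with denominators in $\mathcal D$ and at most $Q$, such that
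\begin{equation}\label{eq:T}
T:=\E\,G_1(x_{v_1})G_2(x_{v_2})\prod_{v\ne v_1,v_2}e(\xi_vx_v)\quad\text{satisfies}\quad|T|\gtrapprox Q^{-2L}.
\end{equation}
The expectation is with respect to $\bigotimes_p\lambda_p^\circ$. From now on $q\le Q^L$ denotes the least common denominator of the $\xi_v$, and $\zeta:=\sum_v\xi_v$.

The maps in Proposition~\ref{prop:law}(1) act transitively on the pairs in $\F_p$ whose difference is a nonzero square. So $(x_{v_1},x_{v_2})$ has the law of $(x,x+z^2)$, where $x\in\wh\Z$ and $z\in\wh\Z^\times$ are uniform and independent. Given this pair, the conditional expectation of $\prod_ve(\xi_vx_v)$ is $e(\zeta x)W(z^2)$, where $W$ has period $q$ and $|W|\le1$. This follows from translation invariance and independence over the primes. Put
\[ \Psi(\theta):=\wh{\psi_1}(-\theta-\zeta)\wh{\psi_2}(\theta),\qquad\gs^*(\xi):=\E_zW(z^2)e(\xi z^2).\]
Then $T$ is the sum of $\Psi(\xi)\gs^*(\xi)$ over the $\xi$ for which $\den\xi$ and $\den(\xi+\zeta)$ both lie in $\mathcal D$.

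\subsection{A weight on the squares}
To imitate the unit $z$ by an integer, we use Heath-Brown's approximant \cite{HB}. Put
\[ u(n):=W(n^2)\sum_{d\le DR}\frac{\mu(d)}{\varphi(d)}c_d(n),\qquad\gs(\xi):=\E_{n\in\wh\Z}\,u(n)e(\xi n^2).\]
Then $|u|\le DR$. Also $u$ is a combination of characters $e(\omega n)$ with $\den\omega\le R^2$, and the moduli of its coefficients sum to at most $R^2$.

Let $s=\den\xi$. Only the terms $d\mid sq$ contribute to $\gs(\xi)$, and
\[ \sum_{d\mid sq}\frac{\mu(d)}{\varphi(d)}c_d(n)=\frac{sq}{\varphi(sq)}\one_{(n,sq)=1}.\]
Hence $\gs(\xi)=\gs^*(\xi)$ if the product of the primes dividing $sq$ is at most $DR$. For every rational $\omega$ we have the Gauss sum bound $|\E_ne(\xi n^2+\omega n)|\le(2/s)^{1/2}$. So both $|\gs(\xi)|$ and $|\gs^*(\xi)|$ are at most $\tau(sq)\,q\,(2/s)^{1/2}$.

Lemma~\ref{lem:energy} applies to $w_j\psi_j$ multiplied by any linear phase. By Cauchy--Schwarz and dyadic summation it gives, uniformly in $\beta\in\R$,
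\begin{equation}\label{eq:tail}
\sum_{R/q<\den\xi\le M^{0.3}}|\Psi(\xi+\beta)|\big(|\gs(\xi)|+|\gs^*(\xi)|\big)\lessapprox q(R/q)^{-\kappa}\le Q^{-3L}.
\end{equation}
Let $\Xi$ be the set of $\xi$ with $\den\xi\in\mathcal D$ and $\den\xi\le R/q$. For these $\xi$ we have $\den(\xi+\zeta)\in\mathcal D$. So \eqref{eq:T} and \eqref{eq:tail} show that $T_0:=\sum_{\xi\in\Xi}\Psi(\xi)\gs^*(\xi)$ satisfies $|T_0|\gtrapprox Q^{-2L}$.

Let $\Xi':=\Xi+D^{-2}\Z/\Z$. On $\Xi'$ we have $\gs=\gs^*$. By the choice of $J_1$ and $J_2$, we have $\Psi(\xi+i/D^2)=e(-i/D^2)\Psi(\xi)$. Summing over $i$ gives
\begin{equation}\label{eq:mainterm}
\Big|\sum_{\xi\in\Xi'}\Psi(\xi)\gs(\xi)\Big|=D^2\,\mathbb P\big(z^2\equiv1\ (D^2)\big)\,|T_0|\gtrapprox Q^{-2L}.
\end{equation}
By Hensel's lemma, $\gs^*(\xi)=0$ unless $\den\xi$ divides $8$ times an odd squarefree number. Since $8\mid D^2$, it follows that
\begin{equation}\label{eq:vanish}
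\gs(\xi)=0\quad\text{if }\xi\notin\Xi'\text{ and }\den\xi\le R/q.
\end{equation}

\subsection{Completing the argument}
Fix a smooth $\chi:\R\to[0,1]$, supported on $[\frac14,2]$ and equal to $1$ on $[\frac13,1]$. Write $\wh\chi(\beta)=\int\chi(t)e(-\beta t)\,dt$, and put
\[ S(\theta):=\sum_{n\ge1}2n\chi(n^2/M)u(n)e(\theta n^2).\]
By orthogonality,
\[ \Sigma:=\frac1{M^2}\sum_y\sum_{n\ge1}\psi_1(y)e(\zeta y)\psi_2(y+n^2)\,2n\chi(n^2/M)u(n)=\int_0^1\Psi(\theta)S(\theta)\,d\theta.\]
Since $P$ has square difference, distinct nonzero terms correspond to distinct pairs counted by $r(A)$. Thus
\begin{equation}\label{eq:upper}
|\Sigma|\ll RM^{-3/2}\alpha^{-2}r(A).
\end{equation}

We now evaluate the integral. Parseval's identity gives $\int_0^1|\Psi|\lessapprox1/\alpha M$. The major arcs consist of the points $\xi+\beta$ with $s=\den\xi\le M^{0.3}$ and $|\beta|\le s^{-1}M^{-0.7}$. They are disjoint.

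\emph{Minor arcs.} By Dirichlet's theorem, any other $\theta$ is within $s^{-2}$ of a reduced fraction with denominator $s\in(M^{0.3},M^{0.7}]$. Weyl's inequality \cite[Lemma~2.4]{Vau} states that, for any real $\omega$,
\[ \sum_{n\le X}e(\theta n^2+\omega n)\ll X^{1+o(1)}\big(s^{-1}+X^{-1}+sX^{-2}\big)^{1/2}.\]
Partial summation gives $|S(\theta)|\lessapprox R^2M^{0.85}$. By \eqref{eq:long}, the minor arcs contribute $\lessapprox R^2N^{1/7-0.15}\le R^{-1}$.

\emph{Major arcs.} On $t>0$, the $j$th derivative of $2t\chi(t^2/M)e(\beta t^2)$ is $O_j(M^{1/2}(sM^{0.2})^{-j})$. Each function $e(\xi n^2+\omega n)$ which occurs has period at most $sR^2\le sM^{0.1}$. Poisson summation therefore gives
\[ S(\xi+\beta)=\gs(\xi)M\wh\chi(-M\beta)+O(M^{-10}).\]
By \eqref{eq:vanish} and \eqref{eq:tail}, the arcs with $\xi\notin\Xi'$ contribute $\lessapprox Q^{-3L}$. If $\xi\in\Xi'$, the arc has radius at least $M^{-0.8}$, so we may extend the integral over $\beta$ to $\R$ with error $O(M^{-10})$. Since $\chi((y'-y)/M)=1$ for $y\in J_1$ and $y'\in J_2$, Fourier inversion gives
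\[ \int_\R\Psi(\xi+\beta)M\wh\chi(-M\beta)\,d\beta=\Psi(\xi).\]

Thus $\Sigma$ differs from the sum in \eqref{eq:mainterm} by $\lessapprox Q^{-3L}$, and so $|\Sigma|\gtrapprox Q^{-2L}$. Combining this with \eqref{eq:upper} and \eqref{eq:long}, we conclude that
\[ r(A)\ge\alpha^2N^{3/2}R^{-2}\ge\alpha^2N^{3/2-C\delta}.\]
This proves Theorem~\ref{thm:main}.

\section{Limitations}\label{sec:limits}

The loss in Theorem~\ref{thm:main} has the correct shape, as the digit construction of \cite{Ruz} shows. Let $\delta\le1/10$, and take the largest $k$ with $(5/2)^k\le N^\delta/2$. Let $A$ consist of the elements of $[N]$ whose base $5$ digits in positions $0,2,\dots,2k-2$ lie in $\{0,2\}$. Then $\alpha\sim(2/5)^k$, so $N^\delta\alpha>1$ and the second alternative is impossible. As $\pm2$ are nonresidues modulo $5$, any difference $n^2$ in $A$ has $5^k\mid n$. Therefore
\[ r(A)\le\alpha N^{3/2}5^{-k}\ll\alpha^2N^{3/2}2^{-k}\ll\alpha^2N^{3/2-3\delta/4}.\]

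Our result falls short of what one would like in two respects. First, the constant $C$ is effective but enormous, since it depends on $L$ and on the primes up to $p_0$. The resulting bound on $s(N)$ is a power saving with no useful numerical value.

Second, one would like to replace $6/7$ by $3/4$. By \cite{Kra}, the theorem would then apply to the largest square-difference-free sets. The exponent $6/7$ comes from \eqref{eq:seven}, at denominators near $N^{2/7}$, where the cases $m=1$ and $m=2$ of Theorem~\ref{thm:sieve} give the same bound. If that theorem held for all real $m\ge1$, then Lemma~\ref{lem:energy} would extend to $\alpha\ge N^{-1/4+\eps}$. We have not been able to prove this.

\end{document}
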